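\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem*{conjecture}{Quadratic Mating Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb T}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mz}{\,\underline{0}\,}
\newcommand{\mo}{\,\underline{1}\,}
\newcommand{\st}{{*}}
\newcommand{\bz}{\mathbf 0}
\newcommand{\bo}{\mathbf 1}

\title[Non-Hausdorff matings]{Non-Hausdorff matings: a counterexample to the Quadratic Mating Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Quadratic Mating Conjecture predicts that two quadratic polynomials with connected, locally connected Julia sets can be glued into a rational map unless they lie in complex conjugate limbs of the Mandelbrot set. We show that it is false. For a dense set of pairs of external angles in non-conjugate limbs, both polynomials are non-renormalizable and have dendrite Julia sets, and yet some ray class is infinite and not closed. The glued space is then not Hausdorff. The examples are given by explicit substitutions.

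In the opposite direction, we prove that for almost every pair of angles in non-conjugate limbs the ray classes are trees of bounded diameter, so that the glued space is a sphere.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of what is known about rational maps comes from cutting them into simpler pieces and gluing the pieces back together. For postcritically finite (PCF) maps both operations are well understood. The decomposition along an invariant multicurve and its inverse, the \emph{amalgam}, were developed by Pilgrim \cite{Pil03}. Dudko, Hlushchanka and Schleicher \cite{DHS22} showed that a PCF rational map with non-empty Fatou set is canonically an amalgam of crochet and Sierpi\'nski maps.

Their proof rests on a description of the gluing \cite[Theorem 3.5]{DHS22}. Two points of the pieces are identified exactly when a finite chain of rays connects them, and each class has a bounded number of points. To carry the theory beyond PCF maps, one has to know whether chains of rays still describe the gluing when the critical orbits are infinite. For the simplest amalgam, the mating of two quadratic polynomials, this is the content of a classical conjecture.

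\subsection{Matings}
Let $P$ and $Q$ be monic quadratic polynomials whose filled Julia sets $K_P$ and $K_Q$ are connected and locally connected. Let $\gamma_P(t)$ and $\gamma_Q(t)$ be the landing points of the external rays of angle $t\in\T=\mathbb R/\mathbb Z$. \emph{Ray equivalence} is the equivalence relation on $K_P\sqcup K_Q$ generated by $\gamma_P(t)\sim\gamma_Q(-t)$. The \emph{topological mating} of Douady and Hubbard \cite{Dou83} is the map induced by $P$ and $Q$ on the quotient.

If the parameters of $P$ and $Q$ lie in complex conjugate limbs of the Mandelbrot set, then a chain of rays closes up into a loop and the quotient is not a sphere. This was expected to be the only obstruction; see \cite{Mil93}, and also \cite{YZ01,AY09}.

\begin{conjecture}
If $P$ and $Q$ do not lie in complex conjugate limbs, then the quotient is a sphere and the topological mating is conjugate to a rational map.
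\end{conjecture}

For PCF polynomials this is the theorem of Rees, Shishikura and Tan Lei \cite{Ree92,Shi00,Tan92}. It was extended to geometrically finite polynomials by Ha\"issinsky and Tan Lei \cite{HT04}, to Siegel polynomials of bounded type by Yampolsky and Zakeri \cite{YZ01}, and to matings of the Basilica with non-renormalizable polynomials by Aspenberg and Yampolsky \cite{AY09}.

A basic unresolved point has been whether ray equivalence is closed; see \cite{PM12,BEK12}. Jung \cite{Jun17} found families of matings with uniformly bounded ray classes. He also found non-Hausdorff matings, but these contain loops of rays and lie in conjugate limbs.

\subsection{A Hausdorff obstruction}
Call a pair of angles $(\alpha,\beta)$ \emph{admissible} if $\alpha$ and $\beta$ lie in the wakes of two different limbs. The \emph{polynomials of the pair} are $P=z^2+c$ and $Q=z^2+c'$, where $c$ and $c'$ are the landing points of the parameter rays of angles $\alpha$ and $-\beta$. They do not lie in conjugate limbs. The following is the main result of this paper.

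\begin{maintheorem}\label{thm:main}
Every non-empty open set of admissible pairs contains a pair whose polynomials $P$ and $Q$ exist and have the following properties:
\begin{enumerate}
\item[(i)] $P$ and $Q$ are non-renormalizable, all their cycles are repelling, and their Julia sets are dendrites (in particular, locally connected);
\item[(ii)] some ray class is countable and has uncountable closure.
\end{enumerate}
Hence the quotient of $K_P\sqcup K_Q$ by ray equivalence is not a Hausdorff space, and the Quadratic Mating Conjecture is false.
\end{maintheorem}

Thus the conjecture fails in every pair of non-conjugate limbs, and it fails before any conformal structure is involved. The failure is already visible among PCF maps: the bound in \cite[Theorem 3.5]{DHS22} has no locally uniform analogue for matings.

\begin{maintheorem}\label{thm:long}
Let $m\ge1$. Every non-empty open set of admissible pairs contains a pair whose polynomials are PCF and have a periodic ray class with at least $m$ rays. For a residual set of admissible pairs, the number of rays in a class is unbounded.
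\end{maintheorem}

\subsection{Typical pairs}
In the sense of measure the picture is the opposite: the topological half of the conjecture holds almost surely.

\begin{maintheorem}\label{thm:ae}
For Lebesgue almost every admissible pair, the ray classes are finite trees of uniformly bounded diameter. Ray equivalence is then closed, and the topological mating is a branched covering of a sphere.
\end{maintheorem}

\subsection{Idea of the construction}
Two rays land together if they have the same itinerary with respect to the critical diameter. We restrict both itinerary relations to a Cantor set of angles, coded by sequences in five letters. We then write down three substitutions $X,Y,Z$ with two properties. First, for every sequence $\xi$ the rays
\[ Z(\xi)\ \overset{P}{\text{---}}\ Y(\xi)\ \overset{Q}{\text{---}}\ X(\xi) \]
form a chain. Second, $X$ preserves the relation of landing together for $P$, and $Z$ preserves it for $Q$. A chain of $n$ rays therefore produces a chain of $3n$ rays, and this step can be repeated indefinitely. The two critical values sit at the free ends of the chains.

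The use of substitutions is modeled on Douady's tuning of angles \cite{Dou86}. Letting two recurrent critical orbits support each other is an idea familiar from the wandering triangles of Blokh and Oversteegen \cite{BO04}.

\subsection{What remains open}
One can weaken the conjecture by replacing ray equivalence with the smallest \emph{closed} equivalence relation containing it, in the spirit of the quotients in \cite{DHS22}. Theorem~\ref{thm:main} shows that this is a different statement, and we do not decide it. We also do not treat the case where one of the polynomials is PCF, and Theorem~\ref{thm:ae} makes no claim about a conformal structure.

\subsection{Organization of this paper}
Section~\ref{sec:background} collects the known results that we use. Section~\ref{sec:model} introduces the symbolic model, and Section~\ref{sec:tripling} constructs the substitutions. Section~\ref{sec:circle} embeds the model in the circle. The three theorems are proved in Section~\ref{sec:proofs}.

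\section{Background}\label{sec:background}

\subsection{Notations and conventions}
We represent non-zero angles by numbers in $(0,1)$ and print binary digits in bold. The \emph{wake} of a limb is the open interval between the two parameter angles at its root. Different wakes have disjoint closures. A quadratic polynomial is \emph{non-renormalizable} if its parameter lies in no small copy of the Mandelbrot set.

\subsection{Itineraries}
Let $\alpha\in(0,1)$, and let $t$ be an angle with $2^jt\neq\alpha$ for all $j\ge1$. The \emph{$\alpha$-itinerary} of $t$ is the sequence $(\nu_j(t))_{j\ge1}$, where $\nu_j(t)=1$ if $2^{j-1}t\in(\frac\alpha2,\frac{\alpha+1}2)$ and $\nu_j(t)=0$ otherwise. If $t$ is not dyadic and has binary digits $d_1d_2\dots$, then
\begin{equation}\label{eq:itin}
\nu_j(t)=1\iff (d_j=\bz\text{ and }2^jt>\alpha)\ \text{ or }\ (d_j=\bo\text{ and }2^jt<\alpha).
\end{equation}

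Let $\alpha$ be an irrational angle in a wake $I$. We say that $\alpha$ is \emph{of tuned type} if there is $n\ge2$ such that
\begin{equation}\label{eq:tuned}
2^{nk}\alpha\in\overline I\ \text{ for all }k\ge0,\qquad \nu_{j+n}(\alpha)=\nu_j(\alpha)\ \text{ whenever }n\nmid j .
\end{equation}
Every irrational angle whose parameter ray accumulates on a small copy of the Mandelbrot set is of tuned type \cite{Dou86,Kel00,Sch04}. An angle in a wake is \emph{regular} if it is dyadic, or irrational and not of tuned type.

\begin{proposition}\label{prop:known}
Let $\alpha$ be regular. The parameter ray of angle $\alpha$ lands at a parameter $c$ in the limb of $\alpha$. All cycles of $z^2+c$ are repelling, its Julia set is a dendrite, and its landing map $\gamma_\alpha$ satisfies $\gamma_\alpha(\alpha)=c$. The polynomial is PCF if $\alpha$ is dyadic, and non-renormalizable if $\alpha$ is irrational. Moreover:
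\begin{enumerate}
\item[(i)] angles with the same $\alpha$-itinerary have the same image under $\gamma_\alpha$;
\item[(ii)] the fibers of $\gamma_\alpha$ are finite;
\item[(iii)] if the orbit of $\alpha$ under doubling is dense, then $\gamma_\alpha^{-1}(c)=\{\alpha\}$, and the union of the fibers with more than one point has measure zero.
\end{enumerate}
\end{proposition}

The first statements combine the theory of Douady and Hubbard with Yoccoz's theorem \cite{Dou93,Hub93,Sch04}. For (i) see \cite{BK92,Kel00}. Statement (ii) and the first half of (iii) follow from Thurston's theory of quadratic laminations \cite{Thu09}. The second half of (iii) is proved in \cite{Zak00}.

\subsection{Ray classes}
Let $(\alpha,\beta)$ be an admissible pair of regular angles, with polynomials $P$ and $Q$. Then $\gamma_P=\gamma_\alpha$, and $\gamma_Q(-t)$ is the complex conjugate of $\gamma_\beta(t)$. We write $s\sim_\alpha t$ if $\gamma_\alpha(s)=\gamma_\alpha(t)$, and define $\sim_\beta$ likewise. Both relations are closed.

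We regard a ray class as a graph, with one edge joining $\gamma_P(t)$ to $\gamma_Q(-t)$ for each of its angles $t$. Its edges form a class of the equivalence relation generated by $\sim_\alpha$ and $\sim_\beta$. By Proposition~\ref{prop:known}(ii), every ray class is countable.

\begin{proposition}\label{prop:pcf}
For an admissible pair of dyadic angles, the ray classes are trees with a uniformly bounded number of edges.
\end{proposition}

Indeed, by \cite{Tan92,Shi00} the topological mating is conjugate to a PCF rational map, so no class contains a loop. The map from binary expansions of angles to the Julia set is a standard coding by inverse branches. The size of its fibers is bounded by the size of the nucleus of the iterated monodromy group \cite{Nek05}; compare \cite[Theorem 3.5]{DHS22}. Proposition~\ref{prop:pcf} is used only for Theorem~\ref{thm:ae}.

\section{A symbolic model}\label{sec:model}

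\subsection{Leaves}
We use three \emph{$P$-letters} $0<\st<1$ and two \emph{$Q$-letters} $a<b$. In all words and sequences, $P$-letters and $Q$-letters alternate. Sequences that begin with letters of the same kind are ordered lexicographically. The \emph{tail} of $\xi=\xi_1\xi_2\dots$ at the place $j$ is $\xi_{j+1}\xi_{j+2}\dots$.

Fix a sequence $\theta$ beginning with a $Q$-letter and a sequence $\eta$ beginning with a $P$-letter. They play the role of the two critical values, and will be specified in \eqref{eq:fixed}.

\begin{definition}\label{def:leaf}
Two sequences $\xi,\xi'$ form a \emph{$P$-leaf} if the following hold.
\begin{enumerate}
\item[(i)] They differ at infinitely many places. At each of these, one has the letter $0$ and the other has $1$, and $\theta$ lies strictly between the two tails.
\item[(ii)] At each place where both have $0$ or both have $1$, the two tails lie strictly on the same side of $\theta$.
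\end{enumerate}
A \emph{$Q$-leaf} is defined in the same way, with $a,b,\eta$ in place of $0,1,\theta$.
\end{definition}

Condition (ii) holds automatically at a place where the longest common prefix of the two tails is not a prefix of $\theta$ (respectively $\eta$). We use this remark throughout.

\subsection{Some words}
Define
\begin{align*}
C&=b\st a0b\st, & R&=b\st a1b\st a,\\
S&=Cb, & S'&=Ca,\\
D&=1S0S1a, & D'&=1S0S'1b,\\
G&=D0S0b0, & N&=GaD,\\
W&=S1a1S1S, & W'&=S'1b1S'1S',\\
V&=N0S1S, & V'&=GbD0S'1S',\\
H&=N1S0R, & H'&=N0S1S',\\
K&=WV1W', & K'&=W'V'1W,\\
T&=KH0W'V, & T'&=K'H0WV',\\
U&=H0WH0R, & U'&=H'1WH'1S'.
\end{align*}
The words $S'<S<R$ all have length $7$. From now on we assume that
\[ \theta\text{ begins with }T,\qquad \eta\text{ begins with }U. \]
In particular, $\theta$ begins with $WN0$ and $\eta$ begins with $N1$.

\subsection{Blocks}
We build leaves from prefixes of $\theta$ and $\eta$. Consider a sequence
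\[ \xi=x_0A_{i_1}x_1A_{i_2}x_2\dots, \]
where the \emph{markers} $x_k$ are $0$ or $1$ and the \emph{blocks} $A_i$ come from the table below. Let $\xi'$ be obtained by changing every marker. Consider a block and the marker after it. The \emph{lower tail} of the block is the tail at this marker of whichever of $\xi,\xi'$ has the smaller letter there. The \emph{upper tail} is the tail of the other sequence.
\[
\begin{array}{l|l|l}
\text{block}&\theta\text{ continues it with}&\text{condition}\\ \hline
A_1=b&\st&\text{none}\\
A_2=b\st a&0\ b\st b&\text{lower tail begins with }b0\text{ or }b\st a\\
A_3=S&1\ a&\text{none}\\
A_4=S1a&1\ S1SGa&\text{upper tail begins with }R,\ S1b1\text{ or }S1SGb\\
A_5=WN&0\ S1S&\text{lower tail begins with }S1S',\text{ upper with }S0R\\
A_6=KN&1\ S0R0S'&\text{upper tail begins with }S0R0S\\
A_7=KH0W'N&0\ S1S&\text{as for }A_5
\end{array}
\]

\begin{lemma}\label{lem:A}
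If every block satisfies its condition, then $\xi,\xi'$ form a $P$-leaf.
\end{lemma}

\begin{proof}
At the marker before a block $A$ the two tails are $A0t_-$ and $A1t_+$, where $t_-$ and $t_+$ are the lower and upper tails of $A$. Comparing the last two columns gives $A0t_-<\theta<A1t_+$ in every row. For $A_3$ we use that all blocks begin with $b$. This proves (i).

At a letter $0$ or $1$ inside a block, the common prefix of the tails is the rest of the block. We determine when this suffix is a prefix of $T$. The blocks $A_1$ and $A_2$ have no such places. For $A_3$ and $A_4$ the suffixes are $b\st b$, $b\st b1a$ and $a$, and none is a prefix of $T$.

The blocks $A_5,A_6,A_7$ end with $0A_4=0S1a$, which does not occur in $W$. So a suffix that is longer than $A_4$ and is a prefix of $T$ must begin with $W$. But $W$ occurs in $T$ only at the beginning. Indeed, $1a$ occurs in $T$ only in this first $W$ and at the ends of the copies of $D$. Each copy of $D$ is followed by $0$ or by $1S0$, whereas in $W$ the word $1a$ is followed by $1S1$.

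This leaves the suffix $A_4$ of $A_5,A_6,A_7$. There the two tails begin with $A_40$ and $A_41S0$. Both are smaller than $\theta=A_41S1\dots$, which proves (ii).
\end{proof}

Now let $\xi=B_{i_1}x_1B_{i_2}x_2\dots$, with markers $x_k\in\{a,b\}$ and blocks from the next table. Define $\xi'$ and the lower and upper tails as before.
\[
\begin{array}{l|l|l}
\text{block}&\eta\text{ continues it with}&\text{condition}\\ \hline
B_1=1&b\ \st&\text{none}\\
B_2=1C&b\ 0&\text{none}\\
B_3=1S0C&b\ 1a0&\text{upper tail begins with }1a1\\
B_4=D0C&b\ 0&\text{none}\\
B_5=G&a\ D1&\text{lower tail begins with }D0\\
B_6=H0C&b\ 1a1S1SGa&\text{upper tail begins with }1a1S1SGb
\end{array}
\]

\begin{lemma}\label{lem:B}
No non-empty proper suffix of a block $B_i$ is a prefix of $\eta$. If every block satisfies its condition, then $\xi,\xi'$ form a $Q$-leaf.
\end{lemma}

\begin{proof}
We have $\eta=D0\dots=1S0S1a0\dots$. Every $B_i$ is a prefix of $B_6=GaD1S0R0C$. After its first letter, $B_6$ contains the letter $1$ five times. The suffixes starting at these places begin with
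\[ 1a,\qquad D1,\qquad 1a,\qquad 1S0R,\qquad 1S', \]
and none of these words is a prefix of $\eta$. The blocks $B_4$ and $B_5$ contain only the first of these five letters, together with the $a$ after it. The blocks $B_1,B_2,B_3$ contain none of them. This proves the first claim, and hence condition (ii).

Condition (i) follows by comparing the last two columns, since all blocks begin with $1$.
\end{proof}

\section{Tripling of chains}\label{sec:tripling}

\subsection{The substitutions}
We need four more words:
\begin{align*}
H''&=GbD0S'1S, & V''&=0S1S1a1S1b1b0S1S1a1R0R,\\
U''&=H''1W'H''1S, & T''&=R0b0R0R\,V''\,0WH'\,1S1a0S0S\,V''.
\end{align*}
Let $r=(|T|+5)/2$. For each letter $x$ we define words $X_x,Y_x,Z_x$, called \emph{cells}:
\[
\begin{array}{c|l|l|l}
x&X_x&Y_x&Z_x\\ \hline
0&D\,0\,T\,(1a)^2&D\,0\,T'\,(1b)^2&0S1S1a\,1\,T''\,(0b)^2\\
\st&D\,(1a)^r&D'\,(1b)^r&0S1R0b\,(0b)^r\\
1&D\,1\,T\,(1a)^2&D'\,1\,T'\,(1b)^2&0S1R0b\,0\,T''\,(0b)^2\\ \hline
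a&1K'H0W\,U''(1a)^2&1KH0W'\,U'(1b)^2&0KH0W'\,U(0b)^2\\
b&1K'H''1W'\,U''(1a)^2&1KH'1W\,U'(1b)^2&0KH0W\,U(0b)^2
\end{array}
\]
Every cell begins with a $P$-letter and ends with a $Q$-letter. The nine upper cells have the same length, and so do the six lower cells. For a word or sequence $\xi$ put $X(\xi)=X_{\xi_1}X_{\xi_2}\dots$, and define $Y(\xi)$ and $Z(\xi)$ similarly.

Since $T$ and $T''$ begin with $b\st$, while $H$ and $H''$ begin with $Ga$ and $Gb$ respectively, we have
\[ X_0<X_\st<X_1,\quad X_a<X_b,\qquad Z_0<Z_\st<Z_1,\quad Z_a<Z_b. \]
Thus $X$ and $Z$ are strictly increasing on the sequences that begin with a given kind of letter. We now define $\theta$ and $\eta$ as the unique solutions of
\begin{equation}\label{eq:fixed}
\theta=T(1a)^2X(\theta),\qquad \eta=U(0b)^2Z(\eta).
\end{equation}

\subsection{Two new leaves}

\begin{proposition}\label{prop:new}
For every sequence $\xi$, the pair $Y(\xi),X(\xi)$ is a $Q$-leaf, and the pair $Y(\xi),Z(\xi)$ is a $P$-leaf.
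\end{proposition}

\begin{proof}
\emph{The $Q$-leaf.} Each of the words
\[ 1a,\ 1b;\quad 1S',\ 1S;\quad 1S0S';\quad D0S',\ D0S;\quad Ga,\ Gb;\quad H0S',\ H0S \]
is a block followed by a marker; the six groups correspond to $B_1,\dots,B_6$. We factor into such words:
\begin{align*}
1W&=1S\cdot1a\cdot1S\cdot1S, & 1W'&=1S'\cdot1b\cdot1S'\cdot1S',\\
H0W&=H0S\cdot1a\cdot1S\cdot1S, & H0W'&=H0S'\cdot1b\cdot1S'\cdot1S',\\
V&=Ga\cdot D0S\cdot1S, & V'&=Gb\cdot D0S'\cdot1S',\\
H'&=Ga\cdot D0S\cdot1S', & D0W'&=D0S'\cdot1b\cdot1S'\cdot1S',
\end{align*}
and $D'=1S0S'\cdot1b$. This gives factorizations of $Y_\st=D'(1b)^r$ and of
\begin{align*}
Y_0&=(D0W')\,V'\,(1W)\,(H0W)\,V'\,(1b)^2,\\
Y_1&=D'\,(1W')\,V'\,(1W)\,(H0W)\,V'\,(1b)^2,\\
Y_a&=(1W)\,V\,(1W')\,(H0W')\,H'\,(1W)\,H'\,(1S')\,(1b)^2,\\
Y_b&=(1W)\,V\,(1W')\,H'\,(1W)\,H'\,(1W)\,H'\,(1S')\,(1b)^2.
\end{align*}
Changing all markers exchanges $W$ with $W'$ and $V$ with $V'$. It turns $D'$ into $D$ and $H'$ into $H''$. Hence it turns $Y_x$ into $X_x$.

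We check the conditions. The block $B_3$ occurs only in $D'$, and its upper tail, which lies in $X(\xi)$, begins with $1a1$. Both tails of $B_5$ always begin with $D0$. At a block $B_6$, the sequence containing $H0W$ continues with $V'$ or $H''$, and both begin with $Gb$. So Lemma~\ref{lem:B} applies.

\emph{The $P$-leaf.} We underline the markers and factor
\begin{align*}
S'&=A_2\mz A_2,\qquad R=A_2\mo A_2,\qquad D=\mo A_3\mz A_4,\\
D'&=\mo A_3\mz S'\mo A_1,\qquad W'=S'\mo A_1\mo S'\mo S',\\
V'&=D\mz A_3\mz A_1\mz A_1\,D\mz S'\mo S',\\
T'&=W'\,V'\mo A_5\mo A_3\mz R\mz A_4\mo A_3\mo A_3\,V'.
\end{align*}
With the abbreviation $E=\mz A_3\mo S'$ we obtain
\begin{align*}
Y_0&=D\mz T'(\mo A_1)^2,\qquad Y_\st=D'(\mo A_1)^r,\qquad Y_1=D'\mo T'(\mo A_1)^2,\\
Y_a&=\mo A_7\,E\mo A_5\,E\mo S'(\mo A_1)^2,\\
Y_b&=\mo A_6\,E\mo A_5\,E\mo A_5\,E\mo S'(\mo A_1)^2.
\end{align*}
Changing all markers exchanges $S'$ with $R$, and turns $V'$ into $V''$ and $T'$ into $T''$. Hence it turns $Y_x$ into $Z_x$. We check the conditions.
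\begin{itemize}
\item After $A_2$, either the next block begins with $b\st a$, or $Y(\xi)$ continues with $\mo A_1\mo$. In the second case the lower tail begins with $b0$.
\item After $A_4$ comes $\mz S'$, or $\mz A_3\mz A_1\mz$, or $\mo A_3\mo A_3V'$. The upper tail then begins with $R$, $S1b1$ or $S1SGb$, respectively.
\item After $A_5$ or $A_7$ comes $E$ or $\mo A_3\mz R$. In both cases the lower tail begins with $S1S'$ and the upper tail with $S0R$.
\item After $A_6$ comes $E\mo A_5$, so the upper tail begins with $S0R0S$.
\end{itemize}
So Lemma~\ref{lem:A} applies.
\end{proof}

\subsection{Old leaves persist}

\begin{proposition}\label{prop:old}
If $\xi,\xi'$ form a $P$-leaf, then so do $X(\xi),X(\xi')$. If $\xi,\xi'$ form a $Q$-leaf, then so do $Z(\xi),Z(\xi')$.
\end{proposition}

\begin{proof}
\emph{$P$-leaves.} The cells $X_0$ and $X_1$ differ only in the letter before $T$. Call this place a \emph{switch}. If $\zeta,\zeta'$ are the tails of $\xi,\xi'$ at a letter $0$ or $1$, then the tails at the corresponding switch are $T(1a)^2X(\zeta)$ and $T(1a)^2X(\zeta')$. By \eqref{eq:fixed} and the monotonicity of $X$, they compare with $\theta$ exactly as $\zeta$ and $\zeta'$ do. So Definition~\ref{def:leaf} holds at all switches.

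Consider any other place with a letter $0$ or $1$. The common prefix $p$ of the two tails ends just before a switch. We may assume that $p$ is a prefix of $\theta$.

We claim that $WN0$ occurs in $X(\xi)$ only directly after switches. The word $1a$ occurs only in the copies of $W$ and $D$ and in the final powers of $1a$. Inside $W$ it is followed by $1S1S$. Elsewhere it is followed by $0$, $1a$, $1S0$, $1S'$ or $1S1a$. So $W$ occurs only where the formulas show it. Apart from the beginning of $T$, it is followed by $H=N1\dots$ or by $H''=Gb\dots$. This proves the claim.

Hence $p$ is a proper prefix of $WN0$, and so does not contain $1a1a$. Since $p$ begins with $b$ and every cell ends with $1a1a$, the word $p$ lies within one cell and is a suffix of $D$. It is therefore one of
\[ S0S1a,\qquad b\st b0S1a,\qquad S1a,\qquad b\st b1a. \]
Only $S1a=A_4$ is a prefix of $\theta$. In that case the tails begin with $A_40$ and $A_41T=A_41S1a\dots$. Both are smaller than $\theta=A_41S1b\dots$, as required.

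\emph{$Q$-leaves.} The cells $Z_a$ and $Z_b$ differ at the four places where $W'$ and $W$ differ. Call the last of them, which precedes $U$, a \emph{switch}. As above, \eqref{eq:fixed} and the monotonicity of $Z$ give Definition~\ref{def:leaf} at all switches. The words between the four places are $B_1,B_2,B_2$, and each of the four places is followed by the letter $1$. So in a cell where $Z(\xi)$ and $Z(\xi')$ differ, the proof of Lemma~\ref{lem:B} covers all places from the first difference up to the switch.

At any remaining place with a $Q$-letter, the common prefix $p$ of the tails ends just before the first difference in some cell. This difference is preceded by $H0C=B_6$. If $p$ is shorter than $B_6$, then it is not a prefix of $\eta$, by Lemma~\ref{lem:B}. So we may assume that $p$ begins with $H=N1\dots$.

The word $0a$ occurs in $Z(\xi)$ only where $G$ meets $a$ in the copies of $N$ shown in the formulas. The copies inside $V$ and $H'$ are followed by $0$. Thus $p$ starts at one of the three copies of $H$ in
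\[ Z_a=0K\,H0W'\,H0W\,H0R\,(0b)^2\quad\text{or}\quad Z_b=0K\,H0W\,H0W\,H0R\,(0b)^2. \]
The second copy follows the switch. A tail starting at the first copy begins with $H0W'$ or $H0WH0W$, so it is smaller than $\eta=H0WH0R\dots$. A tail starting at the third copy begins with $H0R$, so it is larger than $\eta$. In either case both tails lie on the same side of $\eta$.
\end{proof}

\subsection{An infinite chain}
Call a set of sequences \emph{chained} if any two of its elements are joined, within the set, by a finite chain of $P$-leaves and $Q$-leaves. Let $\Sigma$ be the space of sequences beginning with a $P$-letter. For $\xi\in\Sigma$ put
\[ \mathcal C_n(\xi)=\{F_1\circ\dots\circ F_n(\xi): F_1,\dots,F_n\in\{X,Y,Z\}\}. \]

\begin{corollary}\label{cor:chain}
The set $\mathcal C_n(\xi)$ is chained and has $3^n$ elements. Moreover, $\Sigma$ contains a chained set whose closure is a Cantor set.
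\end{corollary}

\begin{proof}
If $\mathcal C$ is chained, then so is $X(\mathcal C)\cup Y(\mathcal C)\cup Z(\mathcal C)$. Indeed, Proposition~\ref{prop:new} joins the three images of each element, and Proposition~\ref{prop:old} joins the two triples that come from the ends of a leaf. So $\mathcal C_n(\xi)$ is chained, by induction.

The maps $X,Y,Z\colon\Sigma\to\Sigma$ are injective. Their images are disjoint, since the first cells have equal length and end with $1a$, $1b$ and $0b$, respectively. Hence $\mathcal C_n(\xi)$ has $3^n$ elements.

If two sequences share their first $k\ge0$ letters, then their images under any one of the three maps share at least $k+1$ letters. So the maps are contractions, and their attractor is a Cantor set. If $\xi$ is the fixed point of $X$, then the sets $\mathcal C_n(\xi)$ increase with $n$. Their union is chained and is dense in the attractor.
\end{proof}

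\begin{lemma}\label{lem:aperiodic}
The set of places of the letter $b$ in $\theta$ is not eventually periodic. Neither is the set of places of the letter $1$ in $\eta$.
\end{lemma}

\begin{proof}
By \eqref{eq:fixed}, $X^n(\theta)$ is a tail of $\theta$. So $\theta$ contains both $X^n(a)$ and $X^n(b)$. These two words share the prefix $X^{n-1}(1)$, whose length tends to infinity. By induction, there is a later place where the first has $a$ and the second has $b$.

Thus the indicator sequence of $b$ has arbitrarily long subwords with two different continuations. This is impossible for an eventually periodic sequence. For $\eta$, argue in the same way with $Z^n(0)$ and $Z^n(1)$.
\end{proof}

\section{From the model to the circle}\label{sec:circle}

Let $I$ and $J$ be non-empty open intervals contained in two different wakes. Choose non-constant binary words $u<w$ and $v$, all of the same length $\ell$, such that the closed dyadic intervals of $u$ and $w$ lie in $I$ and that of $v$ lies in $J$. Put $k=\ell+2$ and
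\[ m_-=\bz\bo^k,\qquad m_+=\bo\bz^k. \]
These two words are consecutive binary numbers, and they differ in every digit. Define a substitution $\Phi$ by
\[ 0\mapsto m_-u,\qquad \st\mapsto m_-w,\qquad 1\mapsto m_+u,\qquad a\mapsto m_-v,\qquad b\mapsto m_+v. \]
We identify the binary sequence $\Phi(\xi)$ with an angle. The map $\Phi$ is continuous and strictly increasing on the sequences that begin with a given kind of letter. Our two angles are
\begin{equation}\label{eq:angles}
\alpha=u\,\Phi(\theta)\in I,\qquad \beta=v\,\Phi(\eta)\in J.
\end{equation}

In these expansions a run of $k$ equal digits must meet the constant part of one of the inserted words $m_\pm$, because consecutive constant parts are only $\ell+1$ digits apart. Therefore $m_-$ and $m_+$ occur only where they were inserted.

\begin{lemma}\label{lem:transfer}
If $\xi,\xi'$ form a $P$-leaf, then $\Phi(\xi)$ and $\Phi(\xi')$ have the same $\alpha$-itinerary. If they form a $Q$-leaf, then $\Phi(\xi)$ and $\Phi(\xi')$ have the same $\beta$-itinerary.
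\end{lemma}

\begin{proof}
Consider a $P$-leaf and a binary place $j$. By \eqref{eq:itin}, we must show that $\alpha$ strictly separates the two binary tails at $j$ if the digits at $j$ differ, and that otherwise the tails lie strictly on the same side of $\alpha$. The digits differ exactly on the words $m_\pm$ that come from places where $\xi$ and $\xi'$ differ. There are three cases.

Suppose first that $j$ is the last digit of a word $m_\pm$ coming from a letter $0$ or $1$. Then the tails are $u\Phi(\zeta)$ and $u\Phi(\zeta')$, where $\zeta,\zeta'$ are the tails of $\xi,\xi'$ at that letter. The claim follows from \eqref{eq:angles} and Definition~\ref{def:leaf}.

Suppose next that $j$ is any other place where the digits differ. Then the tails begin with $\bz^iu$ and $\bo^iu$ for some $i\ge1$. Since $u$ is not constant, their first $\ell$ digits are strictly smaller and strictly larger than $u$, respectively. So $\alpha$ separates them.

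In the remaining case the digits at $j$ agree, and the tails begin with $pm_-$ and $pm_+$ for some word $p$. Suppose that $\alpha$ lies in the closed interval between them. Then $\alpha$ begins with $pm_-$ or $pm_+$. Hence $p$ begins with $u$, and $|p|\equiv\ell\pmod{k+1+\ell}$. This means that $j$ is the last digit of a word $m_\pm$ followed by $u$, which is the first case. This is a contradiction.

The proof for a $Q$-leaf is the same, with $v$ in place of $u$.
\end{proof}

\begin{lemma}\label{lem:regular}
The angles $\alpha$ and $\beta$ are irrational and regular.
\end{lemma}

\begin{proof}
Let $j_1<j_2<\dots$ be the last places of those words $m_\pm$ in $\alpha$ that come from the $Q$-letters of $\theta$. They form an arithmetic progression. The digit at $j_i$ is $\bz$ exactly when the $i$th $Q$-letter is $b$. By Lemma~\ref{lem:aperiodic} these digits are not eventually periodic, so $\alpha$ is irrational.

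Each angle $2^{j_i}\alpha$ begins with $v$ and so lies in $J$. These angles are therefore all on one side of $\alpha$. By \eqref{eq:itin}, the sequence $\nu_{j_i}(\alpha)$ determines the digits at the places $j_i$, so it is not periodic.

Suppose that \eqref{eq:tuned} holds for some $n$. Since $J$ lies in a different wake, the first condition shows that no $j_i$ is divisible by $n$. The second condition then gives $\nu_{j_{i+n}}(\alpha)=\nu_{j_i}(\alpha)$ for all $i$, a contradiction.

For $\beta$ use the $P$-letters of $\eta$. The corresponding digit is $\bz$ exactly for the letter $1$, and the tail begins with $u$ or $w$ and so lies in $I$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Long and infinite ray classes}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $I\times J$ inside the given open set, and define $(\alpha,\beta)$ by \eqref{eq:angles}. Statement (i) follows from Lemma~\ref{lem:regular} and Proposition~\ref{prop:known}.

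By Corollary~\ref{cor:chain} there is a chained set $\mathcal C$ whose closure is a Cantor set. By Lemma~\ref{lem:transfer} and Proposition~\ref{prop:known}(i), all angles in $\Phi(\mathcal C)$ belong to one ray class. This class is countable. Its closure contains $\gamma_P(\Phi(\overline{\mathcal C}))$, which is uncountable because $\Phi$ is injective and $\gamma_P$ has finite fibers. This proves (ii). The class is a non-closed point of the quotient, so the quotient is not Hausdorff.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Take $(\alpha,\beta)$ as above, and let $\xi=(1b)^\infty$. The $3^n$ angles in $\Phi(\mathcal C_n(\xi))$ are periodic, while $\alpha$ and $\beta$ are irrational. So their itineraries do not change when $(\alpha,\beta)$ varies in a small neighborhood. For every pair of regular angles in this neighborhood, the $3^n$ angles lie in one ray class. This applies in particular to dyadic pairs.

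We obtain, for each $n$, a dense open set of admissible pairs in which every pair of regular angles has a class with at least $3^n$ rays. An angle in a wake is regular if its orbit is dense, and angles with dense orbits form a residual set. The second claim follows.
\end{proof}

\subsection{Typical pairs}
Let $(\alpha,\beta)$ be an admissible pair of angles with dense orbits. Call an angle \emph{$\alpha$-shared} if its $\sim_\alpha$-class has more than one element, and define \emph{$\beta$-shared} likewise. Let $\mathcal B$ be the set of angles that are both $\alpha$-shared and $\beta$-shared.

Let $E_\beta$ be the set of angles $t$ for which some $t'\sim_\beta t$ has $\dist(t,t')\ge1/3$. This set is closed, and it has measure zero by Proposition~\ref{prop:known}(iii). The function
\[ \rho_\beta(t)=\sup\{m\in\mathbb N:\dist(2t,\beta)\le2^{1-m}\} \]
is integrable. So $E_\beta$ has an open neighborhood $O_\beta$ with $\int_{O_\beta}(\rho_\beta+1)<1/8$. By Proposition~\ref{prop:known}(iii) and the theorems of Birkhoff and Fubini, almost every admissible pair satisfies the following conditions, and also the conditions obtained by exchanging $\alpha$ and $\beta$:
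\begin{enumerate}
\item[(a)] no iterated preimage of $\alpha$ is $\beta$-shared;
\item[(b)] $\rho_\beta(2^i\alpha)$ is finite for all $i\ge0$, and is $o(i)$ as $i\to\infty$;
\item[(c)] for all large $n$, the sum of $\rho_\beta(2^i\alpha)+1$ over those $i\le n$ with $2^i\alpha\in O_\beta$ is less than $n/4$.
\end{enumerate}
Fix such a pair. By (a) and Proposition~\ref{prop:known}(iii), a ray with angle in $\mathcal B$ does not land at a precritical point on either side.

\begin{lemma}\label{lem:avoid}
There is $\delta>0$ with the following property. For every $t\in\mathcal B$ and all sufficiently large $j$, the angle $2^jt$ is at distance more than $\delta$ from both $\alpha$ and $\beta$.
\end{lemma}

\begin{proof}
Choose $t'\neq t$ with $t'\sim_\alpha t$. Call a time $j\ge0$ \emph{$\alpha$-long} if $\dist(2^jt,2^jt')\ge1/3$. This distance never vanishes, so there are infinitely many $\alpha$-long times. We claim that consecutive $\alpha$-long times $j<j'$ satisfy
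\begin{equation}\label{eq:shadow}
\dist(2^{j+1}t,\alpha)\le2^{1-(j'-j)}.
\end{equation}
Indeed, the chord from $2^jt$ to $2^jt'$ does not meet the diameter with endpoints $\frac\alpha2,\frac{\alpha+1}2$. So the image of its shorter arc misses $\alpha$, and has length at least $2/3$. Hence the shorter arc at time $j+1$ contains $\alpha$. If $j'>j+1$, the length of this arc doubles at each step until time $j'-1$, when it is still less than $1/3$. This gives \eqref{eq:shadow}, which is trivial for $j'=j+1$. We define \emph{$\beta$-long} times in the same way.

Call $(j,n)$ an \emph{$\alpha$-approach} if $\dist(2^jt,\alpha)\le2^{1-n}$, and define \emph{$\beta$-approaches} likewise. Consider an $\alpha$-approach $(j,n)$ with $n\ge n_0$, where $n_0$ is large and depends only on $(\alpha,\beta)$.

\emph{Step 1: no time in $[j,j+n/2]$ is $\beta$-long.} For $0\le i\le3n/4$ we have $\dist(2^{j+i}t,2^i\alpha)\le2^{1-n/4}$. Suppose that $j+i$ is $\beta$-long. Then $2^i\alpha\in O_\beta$. By \eqref{eq:shadow} and (b), the next $\beta$-long time comes after at most
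\[ \rho_\beta(2^{j+i}t)\le\rho_\beta(2^i\alpha)+1 \]
steps. If some time in $[j,j+n/2]$ were $\beta$-long, these waiting times would add up to at least $n/4$. This contradicts (c).

\emph{Step 2: passing to an earlier approach.} Suppose that there is a $\beta$-long time before $j$. Let $k$ be the last one, and let $k+n'$ be the next $\beta$-long time. By Step 1, $k+n'>j+n/2$. By \eqref{eq:shadow}, $(k+1,n')$ is a $\beta$-approach. Iterating $j-k-1$ times gives
\[ \dist(2^{j-k-1}\beta,\alpha)\le2^{-n/2}+2^{1-n}. \]
By (b), with $\alpha$ and $\beta$ exchanged, this forces $j-k-1\ge2n$. In particular $n'\ge2n$ and $k+1<j<k+1+n'$.

Both steps hold with $\alpha$ and $\beta$ exchanged. Start from an approach $(j,n)$ of either kind with $n\ge n_0$, and repeat Step 2 for as long as possible. The times decrease, so we stop at some approach $(j_*,n_*)$. The depths at least double at each step, so $j\le j_*+2n_*$.

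Let $\tau$ be the later of the first $\alpha$-long time and the first $\beta$-long time. Since Step 2 no longer applies, Step 1 gives $j_*+n_*/2<\tau$. Hence $j<4\tau$. The lemma follows with $\delta=2^{1-n_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ae}]
Choose dyadic angles $\alpha'$ and $\beta'$ within $\delta$ of $\alpha$ and $\beta$, and in the same wakes. By Proposition~\ref{prop:pcf}, there is $L$ such that every non-backtracking path in a ray class of $(\alpha',\beta')$ has at most $L$ edges.

Let $t_0,\dots,t_{m+1}$ be the edges of a non-backtracking path in a ray class of $(\alpha,\beta)$. Then $t_1,\dots,t_m\in\mathcal B$. None of their endpoints is precritical. So for every $j$ the edges $2^jt_1,\dots,2^jt_m$ again form a non-backtracking path, and consecutive edges have, alternately, the same $\alpha$-itinerary and the same $\beta$-itinerary.

For large $j$, Lemma~\ref{lem:avoid} shows that these itineraries agree with the $\alpha'$-itineraries and $\beta'$-itineraries. By Proposition~\ref{prop:known}(i), the same edges then form a non-backtracking path for $(\alpha',\beta')$. Hence $m\le L$.

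Thus every ray class is a tree of diameter at most $L+2$, and it is finite by Proposition~\ref{prop:known}(ii). The equivalence relation generated by $\sim_\alpha$ and $\sim_\beta$ is a composition of boundedly many closed relations on a compact space, so it is closed.

Now regard $K_P$, $K_Q$ and the rays between them as the sphere of the formal mating. The ray classes form an upper semicontinuous decomposition of this sphere into non-separating continua. By Moore's theorem \cite{Moo25} the quotient is a sphere, and by \cite{PM12} the induced map is a branched covering.
\end{proof}

\begin{thebibliography}{DHS22}

\bibitem[AY09]{AY09}
M.~Aspenberg and M.~Yampolsky.
Mating non-renormalizable quadratic polynomials.
\emph{Comm. Math. Phys.}, 287:1--40, 2009.

\bibitem[BE+12]{BEK12}
X.~Buff, A.L. Epstein, S.~Koch, D.~Meyer, K.M. Pilgrim, M.~Rees, and Tan Lei.
Questions about polynomial matings.
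\emph{Ann. Fac. Sci. Toulouse Math. (6)}, 21:1149--1176, 2012.

\bibitem[BK92]{BK92}
C.~Bandt and K.~Keller.
Symbolic dynamics for angle-doubling on the circle I. The topology of locally connected Julia sets.
In \emph{Ergodic theory and related topics III}, Lecture Notes in Math. 1514. Springer, 1992.

\bibitem[BO04]{BO04}
A.~Blokh and L.~Oversteegen.
Wandering triangles exist.
\emph{C. R. Math. Acad. Sci. Paris}, 339:365--370, 2004.

\bibitem[DHS22]{DHS22}
D.~Dudko, M.~Hlushchanka, and D.~Schleicher.
A canonical decomposition of postcritically finite rational maps and their maximal expanding quotients.
arXiv:2209.02800, 2022.

\bibitem[Dou83]{Dou83}
A.~Douady.
Syst\`emes dynamiques holomorphes.
\emph{Ast\'erisque}, 105:39--63, 1983.

\bibitem[Dou86]{Dou86}
A.~Douady.
Algorithms for computing angles in the Mandelbrot set.
In \emph{Chaotic dynamics and fractals}. Academic Press, 1986.

\bibitem[Dou93]{Dou93}
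A.~Douady.
Descriptions of compact sets in $\mathbb C$.
In \emph{Topological methods in modern mathematics}. Publish or Perish, 1993.

\bibitem[HT04]{HT04}
P.~Ha\"issinsky and Tan Lei.
Convergence of pinching deformations and matings of geometrically finite polynomials.
\emph{Fund. Math.}, 181:143--188, 2004.

\bibitem[Hub93]{Hub93}
J.H. Hubbard.
Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz.
In \emph{Topological methods in modern mathematics}. Publish or Perish, 1993.

\bibitem[Jun17]{Jun17}
W.~Jung.
Quadratic matings and ray connections.
arXiv preprint, 2017.

\bibitem[Kel00]{Kel00}
K.~Keller.
\emph{Invariant factors, Julia equivalences and the (abstract) Mandelbrot set}.
Lecture Notes in Math. 1732. Springer, 2000.

\bibitem[Mil93]{Mil93}
J.~Milnor.
Geometry and dynamics of quadratic rational maps.
\emph{Experiment. Math.}, 2:37--83, 1993.

\bibitem[Moo25]{Moo25}
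R.L. Moore.
Concerning upper semi-continuous collections of continua.
\emph{Trans. Amer. Math. Soc.}, 27:416--428, 1925.

\bibitem[Nek05]{Nek05}
V.~Nekrashevych.
\emph{Self-similar groups}.
Math. Surveys and Monographs 117. Amer. Math. Soc., 2005.

\bibitem[Pil03]{Pil03}
K.M. Pilgrim.
\emph{Combinations of complex dynamical systems}.
Lecture Notes in Math. 1827. Springer, 2003.

\bibitem[PM12]{PM12}
C.L. Petersen and D.~Meyer.
On the notions of mating.
\emph{Ann. Fac. Sci. Toulouse Math. (6)}, 21:839--876, 2012.

\bibitem[Ree92]{Ree92}
M.~Rees.
A partial description of parameter space of rational maps of degree two, part I.
\emph{Acta Math.}, 168:11--87, 1992.

\bibitem[Sch04]{Sch04}
D.~Schleicher.
On fibers and local connectivity of Mandelbrot and Multibrot sets.
In \emph{Fractal geometry and applications}, Proc. Sympos. Pure Math. 72, Part 1. Amer. Math. Soc., 2004.

\bibitem[Shi00]{Shi00}
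M.~Shishikura.
On a theorem of M.~Rees for matings of polynomials.
In \emph{The Mandelbrot set, theme and variations}, London Math. Soc. Lecture Notes 274, 2000.

\bibitem[Tan92]{Tan92}
Tan Lei.
Matings of quadratic polynomials.
\emph{Ergodic Theory Dynam. Systems}, 12:589--620, 1992.

\bibitem[Thu09]{Thu09}
W.P. Thurston.
On the geometry and dynamics of iterated rational maps.
In \emph{Complex dynamics: families and friends}. A K Peters, 2009.

\bibitem[YZ01]{YZ01}
M.~Yampolsky and S.~Zakeri.
Mating Siegel quadratic polynomials.
\emph{J. Amer. Math. Soc.}, 14:25--78, 2001.

\bibitem[Zak00]{Zak00}
S.~Zakeri.
Biaccessibility in quadratic Julia sets.
\emph{Ergodic Theory Dynam. Systems}, 20:1859--1883, 2000.

\end{thebibliography}
\end{document}
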